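# Large deviations for symmetric exclusion on percolation clusters, random conductances and general networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the full quenched dynamical large deviation principle for the symmetric exclusion process on the supercritical percolation cluster in every dimension $d\ge2$. We also prove it for stationary ergodic conductances with $\mathbb E[\omega+\omega^{-1}]<\infty$, in every dimension. Both results follow from a theorem for arbitrary finite networks whose hypotheses concern only one random walk. The local part of the limiting Dirichlet form contributes a Gaussian cost and its jump part a Poissonian cost. The theorem also covers long jumps and networks converging in the resistance metric.

## 1. Introduction

Kipnis, Olla and Varadhan [KOV] proved the large deviation principle (LDP) for the empirical density of symmetric exclusion on the discrete torus. We study the same problem in a disordered medium.

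The law of large numbers in such media is well understood, because the mean density solves a linear equation. It is known for percolation clusters and random conductances [Fa1, Fa2], for abstract inhomogeneous media [Ja], and for singular conductances in one dimension [FJL, FL]. Large deviations require more. One must control $\eta(x)\eta(y)$, weighted by the energy density of a corrected test function, outside events of superexponentially small probability. These weights can be unbounded or asymptotically singular. The lower bound also involves a nonlinear equation on a space that may have no smooth structure.

**Previous results.** The best results I know are the following.

- Franco and Neumann [FN] treat one slow bond on the circle. They prove the upper bound. Assuming uniqueness for the tilted equation, they prove the lower bound at smooth paths. The related LDP on an interval in weak contact with reservoirs is in [FGLN].
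- Chen [Ch] proves a superexponential replacement lemma on strongly recurrent graphs. He calls its extension to non-translation-invariant transient or weakly recurrent graphs "the key outstanding question" from his work.
- Chen, Hinz and Teplyaev [CHT] announce an LDP for boundary-driven exclusion on the Sierpinski gasket.
- Faggionato [Fa3] proves a replacement lemma on percolation clusters, with spatially uniform weights, to obtain a law of large numbers for zero-range processes.
- For long jumps, large deviations of a Ginzburg–Landau dynamics are studied in [BGM].

I know of no earlier dynamical LDP for exclusion on percolation clusters or among random conductances.

**What is new.** Theorem 1 derives the full LDP from three hypotheses on one random walk. It assumes no uniqueness for a PDE and no smoothness of paths. Theorem 2 verifies the hypotheses for the models in the abstract. Theorem 3 is a superexponential replacement lemma that needs neither recurrence nor symmetry. It answers Chen's question for spatially averaged observables, which is the form needed for large deviations. We treat compact spaces without reservoirs.

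**Method.** The starting idea is that of [FN]. They tilt by functions that jump across the slow bond, keep the exponential unexpanded there, and average over boxes that do not cross it. We do this at all bonds at once. Our tilts are sequences converging in the energy of the medium, and our boxes are its heat kernel.

The replacement lemma combines an inf-convolution argument with the octopus inequality [CLR], used as in [Ch, AK] and in the sharp form of [HKS]. The lower bound combines finite-dimensional optimal tilts with a quantitative version of the $L^1$ uniqueness argument (see [CHT] and its references). We use the entropy formulation of large deviations, as in [Ma].

## 2. Setting and results

Let $Z$ be a compact metric space and let $V_n\subset Z$ be finite, with $N=|V_n|\to\infty$. Assume that the uniform probability $m_n$ on $V_n$ converges weakly to $m$, and put $X=\operatorname{supp}m$. Inner products and norms in $L^2(m_n)$ carry a subscript $n$; those in $L^2(m)$ carry none.

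Let $c_n(x,y)=c_n(y,x)\ge0$, with $c_n(x,x)=0$. These rates include the time scaling. The exclusion process $\eta_t\in\{0,1\}^{V_n}$ exchanges $\eta(x)$ and $\eta(y)$ at rate $c_n(x,y)$. Write
$$\nabla u=u(y)-u(x),\qquad J_n(x,y)=\frac{c_n(x,y)}N,\qquad \mathcal E_n(u)=\frac12\int(\nabla u)^2\,dJ_n .$$
The random walk with rates $c_n$ has generator $L_n$, semigroup $P^n_t$ and transition probabilities $p_t(x,y)$.

Let $(\mathcal E,\mathcal F)$ be a regular Dirichlet form on $L^2(X,m)$ with $1\in\mathcal F$ and $\mathcal E(1)=0$. Denote its generator by $L$ and its semigroup by $P_t$. Set $\mathcal E=\infty$ off $\mathcal F$, and $\mathcal F_b=\mathcal F\cap L^\infty$. We always use quasi-continuous versions. The Beurling–Deny formula [FOT, §§3.2, 4.5] reads
$$\mathcal E(u)=\Gamma(u)(X)+\frac12\int(\nabla u)^2\,dJ .$$
Here $J$ is a symmetric measure off the diagonal. The strongly local energy measures $\Gamma(u,v)$ satisfy the Cauchy–Schwarz inequality and the chain rule for $C^1$ functions.

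For $u_n:V_n\to\mathbb R$ we use three modes of convergence, following [KS].

- $u_n\rightharpoonup u$ means that $\sup_n\|u_n\|_n<\infty$ and $\langle u_n,f\rangle_n\to\langle u,f\rangle$ for all $f\in C(Z)$.
- $u_n\to u$ means that, in addition, $\|u_n\|_n\to\|u\|$.
- $u_n\Rightarrow u$ means that $u_n\to u\in\mathcal F$ and $\mathcal E_n(u_n)\to\mathcal E(u)$.

If $u_n\to u$, then $\|u_n-f\|_n\to\|u-f\|$ for $f\in C(Z)$. It follows that $\to$ is preserved by sums and Lipschitz maps, and that $\langle u_n,v_n\rangle_n\to\langle u,v\rangle$ when $v_n\rightharpoonup v$.

**Hypotheses.**

**(H1) The walk converges.** For $f,g\in C(Z)$ and $t>0$, $\langle f,P^n_tg\rangle_n\to\langle f,P_tg\rangle$.

**(H2) Compactness.** If $\sup_n(\|u_n\|_\infty+\mathcal E_n(u_n))<\infty$, then every subsequence has a further subsequence converging in the sense $\to$.

**(H3) Jumps of the limit are made by single bonds.** Each $u$ in some dense subset of $\mathcal F$ admits $u_n\Rightarrow u$ such that
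$$\liminf_n\int g(\nabla u_n)\,dJ_n\ge\int g(\nabla u)\,dJ$$
for all continuous $g\ge0$ vanishing near $0$.

If the limit is a diffusion, so that $J=0$, then (H3) follows from (H1) by Lemma 3.1(b). Hypothesis (H2) cannot simply be omitted. Two interlaced, disconnected discrete circles satisfy (H1), yet the process is frozen if one is full and the other empty.

**The rate function.** Fix $T>0$. Let $\mathcal D$ be the Skorokhod space of paths on $[0,T]$ with values in the subprobability measures on $Z$, equipped with the bounded-Lipschitz metric. Put
$$\pi^n_t=\frac1N\sum_x\eta_t(x)\delta_x,\qquad \mathfrak E(G)=\int_0^T\mathcal E(G_t)\,dt .$$
Let $\mathcal P\subset\mathcal D$ consist of the continuous paths $\rho_t m$ with $0\le\rho\le1$ and $\mathfrak E(\rho)<\infty$. Let $\mathcal T$ be the vector space of continuous, piecewise affine maps $[0,T]\to\mathcal F_b$.

Set $\chi(v)=v(1-v)$ and $\psi(s)=e^s-1-s$. For $\rho\in\mathcal P$ and $H\in\mathcal T$ define
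$$\ell_\rho(H)=\langle\rho_T,H_T\rangle-\langle\rho_0,H_0\rangle-\int_0^T\langle\rho_t,\partial_tH_t\rangle\,dt+\int_0^T\mathcal E(\rho_t,H_t)\,dt,$$
$$\Lambda_H(\rho)=\ell_\rho(H)-\int_0^T\Big\{\int\chi(\rho_t)\,d\Gamma(H_t)+\int\rho_t(x)(1-\rho_t(y))\,\psi(\nabla H_t)\,dJ\Big\}dt .$$
Let $S(\rho)=\sup_{H\in\mathcal T}\Lambda_H(\rho)$. Given $\gamma:X\to[0,1]$, set $I(\rho)=S(\rho)$ if $\rho\in\mathcal P$ and $\rho_0=\gamma$. Set $I=\infty$ elsewhere on $\mathcal D$.

**Theorem 1.** *Assume (H1)–(H3). Let $\mathbb P_n$ be the law of the exclusion process started from deterministic configurations $\eta^n_0\rightharpoonup\gamma$. Then $I$ has compact level sets. For closed $C\subset\mathcal D$ and open $O\subset\mathcal D$,*
$$\limsup_n\frac1N\log\mathbb P_n(\pi^n\in C)\le-\inf_CI,\qquad \liminf_n\frac1N\log\mathbb P_n(\pi^n\in O)\ge-\inf_OI .$$

**Theorem 2.** *Hypotheses (H1)–(H3) hold in the following cases.*

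**(a) Random media.** *Let $\omega$ be nearest-neighbour conductances on $\mathbb Z^d$ of one of two kinds:*

- *$\omega$ is stationary and ergodic, $\mathbb E[\omega_e+\omega_e^{-1}]<\infty$ for every bond $e$, and $\mathcal C=\mathbb Z^d$;*
- *$d\ge2$, $\mathcal C$ is the infinite cluster of bond percolation with $p>p_c$, and $\omega$ is the indicator of its open bonds.*

*Take $Z=[0,1]^d$, $V_n=n^{-1}(\mathcal C\cap[0,n)^d)$ and $c_n(x/n,y/n)=n^2\omega_{xy}$. Then (H1)–(H3) hold for almost every $\omega$. Here $m$ is Lebesgue measure, $\mathcal F=H^1((0,1)^d)$, $J=0$, and $d\Gamma(u)=\partial u\cdot A\,\partial u\,dx$, where $\partial u$ is the gradient and $A$ is the homogenized matrix (7.1).*

**(b) Long jumps.** *Take $Z=\mathbb T^d$, $V_n=(n^{-1}\mathbb Z/\mathbb Z)^d$ and $c_n(x,y)=N^{-1}|x-y|^{-d-\alpha}$, with $0<\alpha<2$. Here $\mathcal F=H^{\alpha/2}$, $\Gamma=0$ and $dJ=|x-y|^{-d-\alpha}dx\,dy$.*

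**(c) Resistance limits.** *The metric $R$ of $Z$ restricts on $X$ to the resistance metric of a resistance form $(\mathcal E,\mathcal F)$. Moreover, $V_n\to X$ in Hausdorff distance, and $\max_{V_n\times V_n}|R_n-R|\to0$, where $R_n$ is the effective resistance of $\mathcal E_n$.*

In (a) the LDP is quenched, and its rate function is that of [KOV] with diffusivity $A$ and mobility $\chi(\rho)A$.

Case (c) includes Gromov–Hausdorff–Prokhorov convergence to any compact resistance space with a fully supported measure. Examples are the Sierpinski gasket and scaling limits of random trees; see [Cr].

Case (c) also includes exclusion on the circle with rates $n/(W(\frac{x+1}n)-W(\frac xn))$, where $W$ is strictly increasing and right-continuous with periodic increments. Place site $x$ at $W(x/n)$ on the circle of length $W(1)-W(0)$, with its resistance metric. Then $R_n=R$ on $V_n$, and $X$ is the closure of the range of $W$. The continuous map $W^{-1}$ transfers the LDP to $\mathbb T$. Thus dense sets of slow bonds are allowed. For a single slow bond, $\Lambda_H$ is the functional of [FN].

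Sections 3–6 assume (H1)–(H3) and prove Theorem 1. Section 7 proves Theorem 2.

## 3. One-particle estimates

**Lemma 3.1.** *Let $t>0$.*

*(a) If $u_n\to u$, then $P_t^nu_n\Rightarrow P_tu$ and $\liminf\mathcal E_n(u_n)\ge\mathcal E(u)$.*

*(b) Every $u\in\mathcal F$ admits $u_n\Rightarrow u$ with $\|u_n\|_\infty\le\|u\|_\infty$.*

*(c) The relation $\Rightarrow$ is linear. If $u_n\Rightarrow u$ and $v_n\Rightarrow v$, then $\mathcal E_n(u_n,v_n)\to\mathcal E(u,v)$.*

*(d) If $u_n$ is uniformly bounded and $u_n\rightharpoonup u$, then $P^n_tu_n\Rightarrow P_tu$.*

*(e) $\tau_n(t):=N^{-1}\sum_xp_t(x,x)\to0$.*

*Parts (a)–(c) use only (H1).*

*Proof.* (a) By (H1) at times $t$ and $2t$, $P^n_tf\to P_tf$ for continuous $f$. By contractivity, $P_t^nu_n\to P_tu$. By Stone–Weierstrass, $h(-L_n)u_n\to h(-L)u$ for all $h\in C_0[0,\infty)$. Taking $h(\lambda)=\lambda e^{-2t\lambda}$ gives convergence of the energies. Finally, $\mathcal E_n(u_n)\ge\mathcal E_n(P^n_tu_n)$, and $\mathcal E(P_tu)\uparrow\mathcal E(u)$ as $t\downarrow0$.

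(b) The functions $P_tf$, with $t>0$ and $f$ continuous, are dense in $\mathcal F$. Take a diagonal sequence and truncate it. Truncation lowers the energy, and (a) gives the reverse bound.

(c) Apply the liminf inequality to $u_n\pm v_n$ and use the parallelogram law.

(d) By (a) and symmetry, $P^n_{t/2}u_n\rightharpoonup P_{t/2}u$. These functions are bounded and have bounded energy, so (H2) upgrades $\rightharpoonup$ to $\to$. Now apply (a).

(e) Let $\xi_n$ consist of independent uniform signs. Then $\tau_n(t)=\mathbb E\|P^n_{t/2}\xi_n\|_n^2$. Every subsequence has a further one along which $\xi_n\rightharpoonup0$ almost surely. Apply (d) and bounded convergence. ∎

The next lemma separates the Gaussian and Poissonian costs.

**Lemma 3.2.** *Let $U_n=(u^1_n,\dots,u^k_n)$ be uniformly bounded, with $u^i_n\Rightarrow u^i$. Let $\Theta(a,b)$ be smooth on $\mathbb R^k\times\mathbb R^k$ and vanish, together with its first derivatives, on the diagonal. Then*
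$$\int\Theta(U_n(x),U_n(y))\,dJ_n\to\int\Theta(U(x),U(y))\,dJ+\sum_{i,j}\int\partial_{b_i}\partial_{b_j}\Theta(U,U)\,d\Gamma(u^i,u^j).$$

*Proof.* We first show that $u_n\Rightarrow u$ implies $\cos u_n\Rightarrow\cos u$ and $\sin u_n\Rightarrow\sin u$. With $g(s)=s^2/2-1+\cos s\ge0$, put
$$Q_n(u)=\mathcal E_n(\cos u)+\mathcal E_n(\sin u)=\int(1-\cos\nabla u)\,dJ_n=\mathcal E_n(u)-\int g(\nabla u)\,dJ_n .$$
By the chain rule, the corresponding quantity in the limit is
$$Q(u)=\Gamma(u)(X)+\int(1-\cos\nabla u)\,dJ=\mathcal E(u)-\int g(\nabla u)\,dJ .$$
Approximating $g$ from below gives $\limsup Q_n(u_n)\le Q(u)$ for the sequences in (H3).

The function $\sqrt{1-\cos s}$ is $2^{-1/2}$-Lipschitz. Hence $|Q_n(u)^{1/2}-Q_n(v)^{1/2}|\le\mathcal E_n(u-v)^{1/2}$, and likewise for $Q$. By density and Lemma 3.1(c), the limsup bound holds for every $u_n\Rightarrow u$. The liminf inequalities for $\cos u_n$ and $\sin u_n$ now prove the claim.

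Next, cut off $\Theta$ outside a box containing the relevant values and expand it in a Fourier series:
$$\Theta(a,b)=\sum_l\lambda_l\,\phi_l(a)\tilde\phi_l(b).$$
The factors are sines or cosines of linear forms, and the coefficients decay faster than any power of the frequency. Since $\Theta$ vanishes on the diagonal,
$$\Theta(a,b)+\Theta(b,a)=-\sum_l\lambda_l(\phi_l(b)-\phi_l(a))(\tilde\phi_l(b)-\tilde\phi_l(a)).$$
The integral against $J_n$ therefore equals $-\sum_l\lambda_l\mathcal E_n(\phi_l(U_n),\tilde\phi_l(U_n))$. By the claim and dominated convergence, it tends to $-\sum_l\lambda_l\mathcal E(\phi_l(U),\tilde\phi_l(U))$.

The jump part of this sum is $\int\Theta\,dJ$. Its local part is $-\sum_{i,j}\int\partial_{a_i}\partial_{b_j}\Theta(U,U)\,d\Gamma(u^i,u^j)$. Differentiating the identity $\partial_{b_j}\Theta(a,a)=0$ gives the stated formula. ∎

Call measures $\mu_n$ on $V_n$ **diffuse** if for every $a>0$ there is $C_a$ such that, for all large $n$,
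$$\int g\,d\mu_n\le a(1+\mathcal E_n(g))+C_a\|g\|_n\qquad\text{for all }g:V_n\to[0,1].\tag{3.1}$$
For example, $m_n$ is diffuse.

**Lemma 3.3.** *If $u_n\Rightarrow u$ is uniformly bounded, then the measures $\mu_n(x)=\sum_y(\nabla u_n)^2J_n(x,y)$ are diffuse. For $u\in\mathcal F_b$, the analogue of (3.1) holds for $g\in\mathcal F$ with $0\le g\le1$ and*
$$\mu_u(dx)=2\Gamma(u)(dx)+\int_y(\nabla u)^2J(dx,dy).$$

*Proof.* Expanding the products gives
$$\int g\,d\mu_n=2\mathcal E_n(u_n,gu_n)-\mathcal E_n(u_n^2,g).$$
Lemma 3.2 with $\Theta=(b^2-a^2)^2/2$ gives $u_n^2\Rightarrow u^2$. For any $z_n\Rightarrow z$ and any $v$,
$$|\mathcal E_n(z_n,v)|\le\mathcal E_n(z_n-P^n_sz_n)^{1/2}\mathcal E_n(v)^{1/2}+s^{-1}\|z_n\|_n\|v\|_n .$$
Here $\mathcal E_n(z_n-P_s^nz_n)\to\mathcal E(z-P_sz)$, which tends to $0$ with $s$. Apply this to both terms, using $\mathcal E_n(gu_n)\le C(1+\mathcal E_n(g))$. The same proof works for $\mu_u$. ∎

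Call $F:\mathbb R^2\to\mathbb R$ **admissible** if it is smooth and vanishes with its gradient at $0$. For $u^1,u^2\in\mathcal F_b$ and $v\in\mathcal F$ with $0\le v\le1$, define
$$[F(\nabla u^1,\nabla u^2)]_v=\sum_{i,j}\partial_{ij}F(0)\int\chi(v)\,d\Gamma(u^i,u^j)+\int v(x)(1-v(y))F(\nabla u^1,\nabla u^2)\,dJ .$$
This expression is linear in $F$. Since $|F(z)|\le C|z|^2$ on bounded sets,
$$\big|[F]_v-[F]_{v'}\big|\le C\int|v-v'|\,d(\mu_{u^1}+\mu_{u^2}).\tag{3.2}$$
For paths, put
$$[\![F(\nabla H,\nabla G)]\!]_\rho=\int_0^T[F(\nabla H_t,\nabla G_t)]_{\rho_t}\,dt .$$
Thus $\Lambda_H(\rho)=\ell_\rho(H)-[\![\psi(\nabla H)]\!]_\rho$.

**Lemma 3.4.** *Let $\rho^j,\rho\in\mathcal P$, with $\sup_j\mathfrak E(\rho^j)<\infty$ and $\rho^j_t\to\rho_t$ in $L^1(m)$ for every $t$. Then $\ell_{\rho^j}(H)\to\ell_\rho(H)$ and $[\![F(\nabla H,\nabla G)]\!]_{\rho^j}\to[\![F(\nabla H,\nabla G)]\!]_\rho$.*

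*Proof.* The first claim follows from weak convergence in $L^2(0,T;\mathcal F)$. The second follows from (3.2) and Lemma 3.3, letting $j\to\infty$ and then $a\to0$. ∎

## 4. The replacement lemma

A family of observables $Y^{n,\varepsilon}_t(\eta)$ is **negligible** if, for every $\delta>0$,
$$\lim_{\varepsilon\downarrow0}\limsup_n\frac1N\log\mathbb P_n\Big(\Big|\int_0^TY_t^{n,\varepsilon}(\eta_t)\,dt\Big|>\delta\Big)=-\infty .$$

**Theorem 3.** *Fix $k\ge1$. Let $w_n$ be measures on $k$-tuples of distinct sites, all of whose one-site marginals are diffuse. Let $b_n(t,x_1,\dots,x_k)\in[-1,1]$ be continuous in $t$. Then, for arbitrary initial configurations, the following observable is negligible:*
$$Y^{n,\varepsilon}_t(\eta)=\int b_n\Big(\prod_{i=1}^k\eta(x_i)-\prod_{i=1}^kP^n_\varepsilon\eta(x_i)\Big)\,dw_n .$$

Let $\nu$ be the uniform law on $\{0,1\}^{V_n}$. For a density $f$ with respect to $\nu$, write $\mathsf E_f$ for expectation under $f\nu$. Let $f^{xy}$ be $f$ composed with the exchange of $x$ and $y$. Put
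$$D(x,y)=\big\|\sqrt{f^{xy}}-\sqrt f\big\|_{L^2(\nu)}\le\sqrt2,\qquad K=K(f)=\frac12\int D^2\,dJ_n .$$

The exclusion Dirichlet form of $\sqrt f$ is $NK/2$. The Feynman–Kac bound [KL, Appendix 1, Lemma 7.2] therefore reads
$$\log\mathbb E_\nu\, e^{\int_0^TY_t(\eta_t)dt}\le\int_0^T\sup_f\{\mathsf E_fY_t-NK(f)/2\}\,dt .$$
Each configuration has $\nu$-mass $2^{-N}$. So if $\mathsf E_fY_t\le aK(f)+b$ for all $f$ and $t$, then
$$\mathbb E_n\exp\Big\{\frac N{2a}\Big(\int_0^TY_t(\eta_t)\,dt-bT\Big)\Big\}\le2^N.\tag{4.1}$$
By Chebyshev's inequality, a family is negligible if for each $a>0$, all small $\varepsilon$, and then all large $n$,
$$|\mathsf E_fY^{n,\varepsilon}_t|\le a(1+K(f))\qquad\text{for all }f,t.\tag{4.2}$$

**Lemma 4.1.** *For every density $f$:*

*(a) $D$ is a pseudometric.*

*(b) If $x_1,\dots,x_k$ are distinct and $z_1,\dots,z_k$ are distinct, then*
$$\Big|\mathsf E_f\prod_i\eta(x_i)-\mathsf E_f\prod_i\eta(z_i)\Big|\le\sum_iD(x_i,z_i).$$

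*(c) $N^{-1}\sum_{x,y}p_\varepsilon(x,y)D(x,y)^2\le2\varepsilon K$.*

*(d) $\mathsf E_f\,\mathcal E_n(P^n_\varepsilon\eta)\le K+2\tau_n(\varepsilon)/\varepsilon$.*

*Proof.* (a) Fix three sites. Group configurations by their values elsewhere and by the number of particles on these three sites. Classes with $0$ or $3$ particles contribute nothing. In each other class, label the three configurations by the position $x$ of the lone particle or hole, and let $\varphi_x$ be the corresponding value of $\sqrt f$. For each of the three pairs of sites,
$$D(x,y)^2=2^{1-N}\sum_{\text{classes}}(\varphi_x-\varphi_y)^2 .$$
Minkowski's inequality gives the triangle inequality.

(b) Exchanging $x$ and $z$ in a $[0,1]$-valued observable changes its mean by at most $\frac12\|f^{xz}-f\|_{L^1(\nu)}\le D(x,z)$. The arrows $x_i\to z_i$ form disjoint cycles and paths. Exchanging the two ends of each path turns the first product into the second. Now use (a).

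(c) This is the comparison principle of [HKS]; we recall its proof. The octopus inequality [CLR, Theorem 2.3] is stated for functions on permutations, and so applies to functions of $\eta$. It gives, for any site $o$ and weights $w_y\ge0$,
$$\Big(\sum_{y\ne o}w_y\Big)\sum_{y\ne o}w_yD(o,y)^2\ge\frac12\sum_{y,z\ne o}w_yw_zD(y,z)^2 .$$
Take $w_y=p_t(o,y)$ and add $p_t(o,o)\sum_yw_yD(o,y)^2$ to both sides:
$$\sum_yp_t(o,y)D(o,y)^2\ge\frac12\sum_{y,z}p_t(o,y)p_t(o,z)D(y,z)^2 .$$
Summing over $o$ shows that $h(t)=\sum_{x,y}p_t(x,y)D(x,y)^2$ satisfies $h(2t)\le2h(t)$. Hence $h(\varepsilon)\le\varepsilon h'(0)=2\varepsilon NK$.

(d) Let $e_f$ denote the left side, so that
$$e_f=\frac12\int\mathsf E_f[\nabla\eta\,\nabla P^n_{2\varepsilon}\eta]\,dJ_n .$$
For fixed $x\ne y$, write $\nabla P^n_{2\varepsilon}\eta=B+r\nabla\eta$, where
$$r=\tfrac12\big(p_{2\varepsilon}(x,x)+p_{2\varepsilon}(y,y)-2p_{2\varepsilon}(x,y)\big)\in[0,1].$$
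Then $B$ is invariant under the exchange of $x$ and $y$. Consequently
$$\mathsf E_f[B\nabla\eta]=\frac12\int B\,\nabla\eta\,(f-f^{xy})\,d\nu\le D(x,y)\,(\mathsf E_fB^2)^{1/2}.$$
With $s=(\mathsf E_f(\nabla P^n_{2\varepsilon}\eta)^2)^{1/2}$, we obtain
$$\mathsf E_f[\nabla\eta\,\nabla P^n_{2\varepsilon}\eta]\le D\,(s+r)+r\le D^2/2+s^2/2+3r .$$
Since $\mathcal E_n(P^n_{2\varepsilon}\eta)\le\mathcal E_n(P^n_\varepsilon\eta)$, integration gives $e_f\le K+3\int r\,dJ_n$. Finally,
$$\int r\,dJ_n=N^{-1}\operatorname{tr}(-L_nP^n_{2\varepsilon})\le\frac{\tau_n(\varepsilon)}{e\,\varepsilon}.\qquad∎$$

*Proof of Theorem 3.* Fix $f$. Put
$$v=P^n_\varepsilon\eta,\qquad D'(x,y)=\big(\mathsf E_f(v(x)-v(y))^2\big)^{1/2},\qquad\theta(y)=\sum_zp_\varepsilon(y,z)D(y,z).$$
Define the inf-convolution
$$g(x)=1\wedge\min_y\big\{D(x,y)+D'(x,y)+\theta(y)+p_{2\varepsilon}(y,y)\big\}.$$
We claim that, for distinct $x_1,\dots,x_k$,
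$$\Big|\mathsf E_f\Big[\prod_i\eta(x_i)-\prod_iv(x_i)\Big]\Big|\le k\sum_ig(x_i).\tag{4.3}$$

To see this, choose any $y_1,\dots,y_k$. Replacing each $v(x_i)$ by $v(y_i)$ costs at most $\sum_iD'(x_i,y_i)$. The product $\prod_iv(y_i)$ is the average of $\prod_i\eta(z_i)$ over independent $z_i\sim p_\varepsilon(y_i,\cdot)$. Two of the $z_i$ coincide with probability at most
$$\sum_{i<j}p_{2\varepsilon}(y_i,y_j)\le k\sum_ip_{2\varepsilon}(y_i,y_i).$$
Otherwise Lemma 4.1(b) applies, with average cost at most $\sum_i(D(x_i,y_i)+\theta(y_i))$. Minimize over the $y_i$. Since the left side of (4.3) is at most $1$, the claim follows.

The function $g$ has both controlled energy and small norm. Indeed, $|\nabla g|\le D+D'$, and $g(x)\le\theta(x)+p_{2\varepsilon}(x,x)$. Lemma 4.1(c),(d) therefore give
$$\mathcal E_n(g)\le4K+4\tau_n(\varepsilon)/\varepsilon,\qquad\|g\|_n\le\sqrt\varepsilon\,(1+K)+\tau_n(\varepsilon)^{1/2}.$$
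Integrating (4.3) and using (3.1),
$$|\mathsf E_fY^{n,\varepsilon}_t|\le k^2\Big[a\big(1+4K+4\tau_n(\varepsilon)/\varepsilon\big)+C_a\sqrt\varepsilon\,(1+K)+C_a\tau_n(\varepsilon)^{1/2}\Big].$$
Choose $a$, then $\varepsilon$, then $n$, using Lemma 3.1(e). This gives (4.2). ∎

## 5. Local equilibrium and the upper bound

Write each $H\in\mathcal T$ as a finite sum $\sum_ia_i(t)u^i$ with $u^i\in\mathcal F_b$. Fix uniformly bounded $u^i_n\Rightarrow u^i$ and put $H^n_t=\sum_ia_i(t)u^i_n$.

Define $\ell_n(H)$ like $\ell_\rho(H)$, using $\eta,H^n,m_n,\mathcal E_n$. Set
$$[\![F(\nabla H,\nabla G)]\!]_n=\int_0^T\!\!\int\eta_t(x)(1-\eta_t(y))F(\nabla H^n_t,\nabla G^n_t)\,dJ_n\,dt,$$
and $\Lambda^n_H=\ell_n(H)-[\![\psi(\nabla H)]\!]_n$.

Let $\mathbb P_n^H$ be the law of the process in which a particle jumps from $x$ to an empty site $y$ at rate $c_n(x,y)e^{\nabla H^n_t}$. Girsanov's formula for Markov chains gives
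$$d\mathbb P^H_n/d\mathbb P_n=\exp(N\Lambda_H^n).$$

We write $\operatorname{Ent}(\mathbb Q)$ for relative entropy with respect to $\mathbb P_n$. We use the standard inequalities
$$\mathbb E_{\mathbb Q}Y\le\operatorname{Ent}(\mathbb Q)+\log\mathbb E_ne^Y,\qquad \mathbb Q(B)\log\frac1{\mathbb P_n(B)}\le\operatorname{Ent}(\mathbb Q)+\log2.\tag{5.1}$$

**Proposition 5.1.** *Suppose $\limsup N^{-1}\operatorname{Ent}(\mathbb Q_n)\le h<\infty$ along a subsequence. Then the laws of $\pi^n$ under $\mathbb Q_n$ are tight. If $\pi^n$ converges in law along a further subsequence, its limit $\rho$ has the following properties.*

*(a) Almost surely $\rho\in\mathcal P$ and $\rho_0=\gamma$. Moreover, $\mathbb E\,\mathfrak E(\rho)\le2(h+\log2)$.*

*(b) Any finite family of variables $\ell_n(H)$ and $[\![F(\nabla H,\nabla G)]\!]_n$, with $F$ admissible, converges in law jointly with $\pi^n$. The limits are $\ell_\rho(H)$ and $[\![F(\nabla H,\nabla G)]\!]_\rho$.*

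*(c) $\mathbb E\,I(\rho)\le h$.*

*Proof.* **Tightness.** Fix $f\in C(Z)$ and $s>0$, and put $u_n=P^n_sf$. The quantities $\|u_n\|_\infty$, $\|L_nu_n\|_n$ and $\mathcal E_n(u_n)$ are bounded in $n$. Thus, for $\lambda>0$ and some $C=C(\lambda,s,f)$, the processes
$$\exp\{N(\pm\lambda\langle\eta_t-\eta_r,u_n\rangle_n-C(t-r))\},\qquad t\ge r,$$
are $\mathbb P_n$-supermartingales. Hence
$$\mathbb P_n\Big(\sup_{r\le t\le r+\zeta}|\langle\eta_t-\eta_r,u_n\rangle_n|>\delta\Big)\le2e^{-N(\lambda\delta-C\zeta)}.$$
Also $|\langle\eta,f-u_n\rangle_n|\le\|f-u_n\|_n\to\|f-P_sf\|$, which is small for small $s$. Take a union bound over a time grid, then let $\zeta\to0$ and $\lambda\to\infty$. For every $\delta>0$ this gives
$$\lim_{\zeta\downarrow0}\limsup_n\frac1N\log\mathbb P_n\Big(\sup_{|t-r|\le\zeta}|\langle\eta_t-\eta_r,f\rangle_n|>\delta\Big)=-\infty .$$
By (5.1), the laws under $\mathbb Q_n$ are tight and their limits are carried by continuous paths. Since $\pi^n_t\le m_n$, these paths have densities in $[0,1]$. They start at $\gamma$.

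**(a)** Lemma 4.1(d), (4.1) and (5.1) give
$$\limsup_n\mathbb E_{\mathbb Q_n}\int_0^T\mathcal E_n(P^n_\varepsilon\eta_t)\,dt\le2(h+\log2).$$
By Skorokhod's representation we may assume that $\pi^n\to\rho$ almost surely. Lemma 3.1(d) then gives
$$P^n_\varepsilon\eta_t\Rightarrow P_\varepsilon\rho_t\qquad\text{for every }t.\tag{5.2}$$
Apply Fatou's lemma, and then let $\varepsilon\downarrow0$ by monotone convergence.

**(b)** We first show that replacing $\eta$ by $P^n_\varepsilon\eta$ causes an error that vanishes in $\mathbb Q_n$-probability as $n\to\infty$ and then $\varepsilon\downarrow0$. By (5.1), negligible observables have this property.

For $[\![F]\!]_n$, we have $|F(\nabla H^n_t,\nabla G^n_t)|\le C\sum_i(\nabla u_n^i)^2$, where the $u^i_n$ are the functions used to build $H^n$ and $G^n$. Expand $\eta(x)(1-\eta(y))$, and apply Lemma 3.3 and Theorem 3 with $k=1,2$.

For the energy term of $\ell_n$, Lemma 4.1(b) gives $\mathcal E_n(\mathsf E_f\eta)\le K$. Therefore
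$$|\mathsf E_f\,\mathcal E_n(\eta-P^n_\varepsilon\eta,H^n_t)|\le K^{1/2}\,\mathcal E_n(H^n_t-P^n_\varepsilon H^n_t)^{1/2},$$
and (4.2) holds by Lemma 3.1. The other terms of $\ell_n$ change by at most $C\sum_i\|u^i_n-P^n_\varepsilon u^i_n\|_n$.

After the replacement, use (5.2) and Lemma 3.2 with
$$\Theta\big((v,a),(v',b)\big)=v(1-v')F(b-a).$$
By bounded convergence in $t$, the replaced variables converge almost surely to $\ell_{P_\varepsilon\rho}(H)$ and $[\![F]\!]_{P_\varepsilon\rho}$. By Lemma 3.4, these tend to $\ell_\rho(H)$ and $[\![F]\!]_\rho$ as $\varepsilon\downarrow0$. This proves (b).

**(c)** For each integer $M$, choose a countable subset of $\{H\in\mathcal T:|H|\le M\}$ that is dense for the norm of the separable space $H^1(0,T;\mathcal F)$. Enumerate their union as $G^1=0,G^2,\dots$. The map $H\mapsto\Lambda_H(\rho)$ is continuous on each of these sets. Thus
$$S(\rho)=\sup_j\Lambda_{G^j}(\rho)\qquad\text{for all }\rho\in\mathcal P.\tag{5.3}$$
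Since $\mathbb E_n\exp(N\max_{j\le k}\Lambda^n_{G^j})\le k$, (5.1) gives
$$\mathbb E_{\mathbb Q_n}\max_{j\le k}\Lambda^n_{G^j}\le N^{-1}(\operatorname{Ent}(\mathbb Q_n)+\log k).$$
The maximum is nonnegative. By (b) and Fatou's lemma, $\mathbb E\max_{j\le k}\Lambda_{G^j}(\rho)\le h$. Let $k\to\infty$. ∎

**Proof of the upper bound.** Let $C$ be closed, and suppose that $-N^{-1}\log\mathbb P_n(\pi^n\in C)\to h<\infty$ along a subsequence. The conditional law given $\{\pi^n\in C\}$ has entropy $-\log\mathbb P_n(\pi^n\in C)$. Any limit $\rho$ lies in $C$ almost surely. Proposition 5.1(c) gives $\inf_CI\le\mathbb E\,I(\rho)\le h$. ∎

## 6. The lower bound

The derivative of $H\mapsto\Lambda_H(\rho)$ in the direction $G$ is
$$\Lambda'_H(\rho;G)=\ell_\rho(G)-[\![(e^{\nabla H}-1)\nabla G]\!]_\rho .$$
The identity $\psi(h+g)=\psi(h)+(e^h-1)g+e^h\psi(g)$ gives
$$\Lambda_{H+G}(\rho)=\Lambda_H(\rho)+\Lambda'_H(\rho;G)-[\![e^{\nabla H}\psi(\nabla G)]\!]_\rho.\tag{6.1}$$
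We say that $\sigma\in\mathcal P$ **solves the $H$-equation** if $\Lambda'_H(\sigma;G)=0$ for all $G\in\mathcal T$. Put
$$\Upsilon(h)=he^h-e^h+1,\qquad\Psi(H)=\int_0^T\Big\{\Gamma(H_t)(X)+\int\psi(\nabla H_t)\,dJ\Big\}dt .$$
Since $\Upsilon(h)=h(e^h-1)-\psi(h)$,
$$\Lambda'_H(\rho;H)=0\quad\text{implies}\quad\Lambda_H(\rho)=[\![\Upsilon(\nabla H)]\!]_\rho.\tag{6.2}$$

### Stability and the tilted process

**Lemma 6.1.** *Let $\sigma,\rho\in\mathcal P$ have the same initial value. Suppose that $\sigma$ solves the $H$-equation, and that*
$$|\Lambda'_H(\rho;G)|\le\alpha(1+\mathfrak E(G))\qquad\text{for all }G\in\mathcal T\text{ with }|G|\le1 .$$
*Then, for every $\delta>0$,*
$$\sup_t\|\sigma_t-\rho_t\|_{L^1(m)}\le\delta\log(1+1/\delta)+\delta\Psi(H)+\alpha\big(1+\delta^{-2}\mathfrak E(\sigma-\rho)\big).$$
*In particular, the $H$-equation has at most one solution with a given initial value.*

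*Proof.* Put $w=\sigma-\rho$. For $G\in\mathcal T$ with $|G|\le1$, the assumptions give
$$\langle w_T,G_T\rangle-\int_0^T\langle w_t,\partial_tG_t\rangle\,dt\le\int_0^T\mathcal R_t(G_t)\,dt+\alpha(1+\mathfrak E(G)),\tag{6.3}$$
where
$$\mathcal R_t(u)=-\mathcal E(w_t,u)+[(e^{\nabla H_t}-1)\nabla u]_{\sigma_t}-[(e^{\nabla H_t}-1)\nabla u]_{\rho_t}.$$
As $H$ is bounded, Cauchy–Schwarz shows that the right side of (6.3) is continuous on $L^2(0,T;\mathcal F)$. By piecewise affine interpolation, (6.3) extends to all $G\in H^1(0,T;\mathcal F)$ with $|G|\le1$.

Let $\beta(s)=s/(\delta+|s|)$. We claim that
$$\int_0^T\mathcal R_t(\beta(w_t))\,dt\le\delta\Psi(H).\tag{6.4}$$

*Local part.* Omit $t$. We have $|\chi(\sigma)-\chi(\rho)|\le|w|$ and $\beta'(s)s^2\le\delta$. So the local part of $\mathcal R(\beta(w))$ is
$$-\int\beta'(w)\,d\Gamma(w)+2\int(\chi(\sigma)-\chi(\rho))\beta'(w)\,d\Gamma(H,w)\le\int\beta'(w)w^2\,d\Gamma(H)\le\delta\,\Gamma(H)(X).$$

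*Jump part.* Put $h=\nabla H$. After symmetrization, the jump part is $\frac12\int\nabla\beta(w)\,(j(\sigma)-j(\rho))\,dJ$, where
$$j(v)=e^hv(x)(1-v(y))-e^{-h}v(y)(1-v(x)).$$
Put $p=w(x)$, $q=w(y)$ and $\bar v=(\sigma+\rho)/2$. Then $j(\sigma)-j(\rho)=ap-bq$, with
$$a=e^h(1-\bar v(y))+e^{-h}\bar v(y),\qquad b=e^h\bar v(x)+e^{-h}(1-\bar v(x)).$$
Both $a$ and $b$ lie in $[e^{-|h|},e^{|h|}]$. If $pq\le0$, then $(\beta(q)-\beta(p))(ap-bq)\le0$. If $pq>0$, this product equals
$$\frac{\delta\,(q-p)(ap-bq)}{(\delta+|p|)(\delta+|q|)}\le\frac{\delta\,(\sqrt a-\sqrt b)^2\,pq}{(\delta+|p|)(\delta+|q|)}\le\delta\,(\psi(h)+\psi(-h)).$$
Integrating proves (6.4).

*Time derivative.* We use the regularization of [AL]. Fix $0<r<\tau\le T$ and take
$$G_t=\frac1r\int_t^{t+r}\beta(w_s)\mathbf 1_{\{s\le\tau\}}\,ds .$$
Then $G_T=0$ and $|G|\le1$. Set $w_t=0$ for $t<0$. Let $B(s)=|s|-\delta\log(1+|s|/\delta)$, a convex primitive of $\beta$. The left side of (6.3) equals
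$$\frac1r\int_0^\tau\langle w_t-w_{t-r},\beta(w_t)\rangle\,dt\ge\frac1r\int_{\tau-r}^\tau\!\int B(w_t)\,dm\,dt .$$
The path $w$ is weakly continuous in $L^2(m)$. Hence the lower limit as $r\downarrow0$ is at least $\|w_\tau\|_{L^1}-\delta\log(1+1/\delta)$.

Meanwhile $G\to\beta(w)\mathbf 1_{[0,\tau]}$ in $L^2(0,T;\mathcal F)$. The estimates proving (6.4) hold for almost every $t$, so they also apply on $[0,\tau]$. Together with $\mathcal E(\beta(w_t))\le\delta^{-2}\mathcal E(w_t)$, they give the lemma. ∎

**Lemma 6.2.** *For $H\in\mathcal T$, the $H$-equation has a unique solution $\sigma$ with $\sigma_0=\gamma$. It satisfies $\mathfrak E(\sigma)\le2(\Lambda_H(\sigma)+\log2)$. For every open $O\ni\sigma$,*
$$\liminf_nN^{-1}\log\mathbb P_n(\pi^n\in O)\ge-\Lambda_H(\sigma).$$

*Proof.* Under $\mathbb P^H_n$, the variable
$$\ell_n(G)-[\![(e^{\nabla H}-1)\nabla G]\!]_n$$
is the terminal value of a mean-zero Dynkin martingale. Its variance is at most $CN^{-1}\int_0^T\mathcal E_n(G^n_t)\,dt$, which tends to $0$. Taking $G=H$ shows that
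$$N^{-1}\operatorname{Ent}(\mathbb P^H_n)=\mathbb E^H_n[\![\Upsilon(\nabla H)]\!]_n .$$
The variables $[\![\Upsilon(\nabla H)]\!]_n$ are uniformly bounded, so Proposition 5.1 applies.

Every limit $\sigma$ almost surely satisfies $\Lambda'_H(\sigma;G^j)=0$ for all $j$. By density, it solves the $H$-equation. By Lemma 6.1 the limit is deterministic and the whole sequence converges.

Proposition 5.1(b) and (6.2) now give $N^{-1}\operatorname{Ent}(\mathbb P_n^H)\to\Lambda_H(\sigma)$. The energy bound follows from Proposition 5.1(a). The probability bound follows from (5.1), because $\mathbb P^H_n(\pi^n\in O)\to1$. ∎

### Proof of the lower bound

Let $O$ be open and let $\rho\in O$ satisfy $I(\rho)<\infty$. Write $S=S(\rho)$. We must show that
$$\liminf_nN^{-1}\log\mathbb P_n(\pi^n\in O)\ge-S.\tag{6.5}$$
In Steps 1–3 we assume that $\kappa\le\rho\le1-\kappa$ for some $\kappa>0$. Then the weights $\chi(\rho)$ and $\rho(x)(1-\rho(y))$ lie in $[\kappa^2,1]$.

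**Step 1: optimal tilts.** Let $\mathcal T_l=\operatorname{span}(G^1,\dots,G^l)$. Since $\psi(h)+\psi(-h)\ge h^2$,
$$\Lambda_H(\rho)\le\ell_\rho(H)-\kappa^2\mathfrak E(H).$$
If $\mathfrak E(G)=0$, then $\Lambda_{H+sG}(\rho)=\Lambda_H(\rho)+s\ell_\rho(G)$ for all real $s$. So $S<\infty$ forces $\ell_\rho(G)=0$. Modulo these null directions, $\Lambda_H(\rho)$ tends to $-\infty$ at infinity in $\mathcal T_l$. It therefore has a maximizer $H^l\in\mathcal T_l$. By maximality and (5.3),
$$\Lambda'_{H^l}(\rho;G)=0\quad(G\in\mathcal T_l),\qquad e_l:=S-\Lambda_{H^l}(\rho)\downarrow0.\tag{6.6}$$
Comparing power series gives $\Upsilon(h)+\Upsilon(-h)\ge\psi(h)+\psi(-h)$. Thus (6.2) yields $\Psi(H^l)\le\kappa^{-2}S$.

Let $\sigma^l$ solve the $H^l$-equation with initial value $\gamma$. By (6.2) and comparison of the weights,
$$\Lambda_{H^l}(\sigma^l)=[\![\Upsilon(\nabla H^l)]\!]_{\sigma^l}\le\kappa^{-2}[\![\Upsilon(\nabla H^l)]\!]_\rho\le\kappa^{-2}S .$$
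Lemma 6.2 gives $\sup_l\mathfrak E(\sigma^l)<\infty$.

**Step 2: the paths converge.** Let $G\in\mathcal T$ with $|G|\le1$, and let $0<s\le1/2$. We have $\psi(z)\le z^2$ for $|z|\le1$, and $e^h\le2\psi(h)+2$ for all $h$. Hence
$$[\![e^{\nabla H^l}\psi(\pm s\nabla G)]\!]_\rho\le s^2\big(4\mathfrak E(G)+8\Psi(H^l)\big).$$
Apply (6.1) to $\pm sG$ and use $\Lambda_{H^l\pm sG}(\rho)\le S$. This gives
$$|\Lambda'_{H^l}(\rho;G)|\le e_l/s+s\big(4\mathfrak E(G)+8\kappa^{-2}S\big).$$
Choose $s=s_l\to0$ with $e_l/s_l\to0$. Lemma 6.1 then applies with constants $\alpha_l\to0$. Letting $l\to\infty$ and then $\delta\to0$, we get
$$\sup_t\|\sigma^l_t-\rho_t\|_{L^1(m)}\to0 .$$

**Step 3: the costs.** Fix $k\le l$ and put $G=H^k-H^l\in\mathcal T_l$. Both $\Lambda'_{H^l}(\sigma^l;G)$ and $\Lambda'_{H^l}(\rho;G)$ vanish. Using (6.1) twice and comparing the weights,
$$\begin{aligned}\Lambda_{H^l}(\sigma^l)-\Lambda_{H^k}(\sigma^l)&=[\![e^{\nabla H^l}\psi(\nabla G)]\!]_{\sigma^l}\\&\le\kappa^{-2}[\![e^{\nabla H^l}\psi(\nabla G)]\!]_\rho=\kappa^{-2}(e_k-e_l).\end{aligned}$$
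For fixed $k$, Lemma 3.4 gives $\Lambda_{H^k}(\sigma^l)\to\Lambda_{H^k}(\rho)\le S$. Letting $l\to\infty$ and then $k\to\infty$ yields $\limsup_l\Lambda_{H^l}(\sigma^l)\le S$. Since $\sigma^l\in O$ for large $l$, Lemma 6.2 proves (6.5).

**Step 4: removing the bounds on $\rho$.** As in [FN], put $\rho^\kappa=\kappa+(1-2\kappa)\rho$ for $0<\kappa<1/2$. Then $\ell_{\rho^\kappa}=(1-2\kappa)\ell_\rho$. For $p,q\in[0,1]$, the inequality $p+q\ge2pq$ gives
$$(\kappa+(1-2\kappa)p)(\kappa+(1-2\kappa)q)\ge(1-2\kappa)pq .$$
Hence $\Lambda_H(\rho^\kappa)\le(1-2\kappa)\Lambda_H(\rho)$, and $S(\rho^\kappa)\le S$.

The initial value has changed, and we correct this by a coupling. Flip each site of $\eta^n_0$ independently with probability $\kappa$. By the law of large numbers, there are deterministic configurations $\tilde\eta^n_0\rightharpoonup\rho^\kappa_0$ that differ from $\eta^n_0$ at no more than $2\kappa N$ sites for large $n$. Run both processes with the same exchange clocks. The number of discrepancies is conserved.

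If $\tilde\pi^n$ is within $\kappa$ of $\rho^\kappa$, then $\pi^n$ is within $4\kappa$ of $\rho$. For small $\kappa$ this implies $\pi^n\in O$. Steps 1–3, applied to $\tilde\eta^n_0$ and $\rho^\kappa$, prove (6.5). ∎

### Compact level sets

Suppose $I(\rho^j)\le h$ for all $j$. By the lower bound, we can choose $n_j\uparrow\infty$ so that $\pi^{n_j}$ lies within $1/j$ of $\rho^j$ with probability at least $\exp\{-|V_{n_j}|(h+1/j)\}$. Condition on this event and apply Proposition 5.1.

Along a subsequence, the conditional laws of $\pi^{n_j}$ converge. The Dirac masses at $\rho^j$ converge to the same limit. Thus $\rho^j$ converges along this subsequence to some path $\rho$, and Proposition 5.1(c) gives $I(\rho)\le h$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

**Lemma 7.1.** *Hypothesis (H1) follows from (H2) and the following two conditions.*

**(G1)** *If $u_n\to u$ along a subsequence and $u_n$ is uniformly bounded, then $\liminf\mathcal E_n(u_n)\ge\mathcal E(u)$.*

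**(G2)** *Each $u$ in some dense subset of $\mathcal F$ admits $u_n\to u$ with $\limsup\mathcal E_n(u_n)\le\mathcal E(u)$.*

*Proof.* Fix $f\in C(Z)$ and $\lambda>0$. The minimum of $\mathcal E_n(u)+\lambda\|u\|_n^2-2\langle u,f\rangle_n$ is $-\langle f,(\lambda-L_n)^{-1}f\rangle_n$. The minimizers are uniformly bounded and have bounded energy. By (H2), (G1) and (G2), the minima converge to $-\langle f,(\lambda-L)^{-1}f\rangle$.

Thus the Stieltjes transforms of the spectral measures of $f$ converge. The measures converge vaguely, so $\langle f,P^n_tf\rangle_n\to\langle f,P_tf\rangle$. Polarization gives (H1). ∎

### (a) Random media

Let $T_x$ denote the shifts of the environment, and let $\vartheta=\mathbb P(0\in\mathcal C)$. For integrable $Y$, the ergodic theorem gives, almost surely and for all $f\in C(Z)$,
$$n^{-d}\sum_{x\in[0,n)^d\cap\mathbb Z^d}f(x/n)\,Y(T_x\omega)\to\mathbb E[Y]\int f .$$
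We use this for countably many $Y$. In particular $N\sim\vartheta n^d$, and $m_n$ converges to Lebesgue measure. We identify functions on $V_n$ with functions on $nV_n$.

**(H2) for positive conductances.** By Cauchy–Schwarz,
$$n^{1-d}\sum_{\text{bonds}}|\nabla u|\le\Big(n^{-d}\sum_{\text{bonds}}\omega_e^{-1}\Big)^{1/2}\mathcal E_n(u)^{1/2}.$$
For a sequence as in (H2), the piecewise constant extensions are thus bounded in $BV\cap L^\infty$. Hence they are precompact in $L^2$.

**(H2) for percolation.** Let $q_t$ be the transition density of the rate-one walk on $\mathcal C$ with respect to the degree measure. Barlow [Ba, Theorem 1 and (0.5)] proves that
$$q_t(x,y)\ge c_1t^{-d/2}e^{-c_2|x-y|_1^2/t}\qquad\text{for }t\ge1\vee S_x\vee|x-y|_1,$$
where $\mathbb P(x\in\mathcal C,\,S_x\ge s)\le Ce^{-cs^{\epsilon}}$ for some $\epsilon>0$. By Borel–Cantelli, almost surely $S_x\le n$ on $nV_n$ for all large $n$.

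Let $u_n$ be as in (H2). Let $\zeta$ be a Lipschitz cutoff vanishing near $\partial Z$, and extend $v_n=\zeta u_n$ by zero to $\mathcal C$. Then $\sum_{\text{open bonds}}(\nabla v_n)^2\le C_\zeta n^{d-2}$. The spectral theorem gives
$$\sum_{x,y\in\mathcal C}q_t(x,y)(v_n(x)-v_n(y))^2\le2t\,C_\zeta n^{d-2}.$$
Take $t=(\delta n)^2$, with $1/\delta$ an integer. For large $n$ we get
$$(\delta n)^{-d}\sum_{x,y\in nV_n,\ |x-y|_\infty\le\delta n}(v_n(x)-v_n(y))^2\le C'_\zeta\,\delta^2n^d .$$
Partition $Z$ into cubes of side $\delta$. Each contains asymptotically $\vartheta(\delta n)^d$ sites. So $v_n$ is within $O_\zeta(\delta)$, in $\|\cdot\|_n$, of its averages over these cubes. There are finitely many averages, and they are bounded. Also $\limsup_n\|u_n-v_n\|_n$ can be made arbitrarily small by the choice of $\zeta$. A diagonal argument proves (H2).

**The homogenized matrix.** The rest is the classical corrector argument, with Tartar's oscillating test functions. Put $\omega_i=\omega_{0,e_i}$ and $D_i\phi=\phi\circ T_{e_i}-\phi$. Define
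$$\xi\cdot A\xi=\vartheta^{-1}\inf_{\phi\text{ bounded}}\sum_i\mathbb E\big[\omega_i(\xi_i+D_i\phi)^2\big].\tag{7.1}$$
Consider the Hilbert space of random vectors with squared norm $\sum_i\mathbb E[\omega_i\Phi_i^2]$. Let $\Phi^j$ be the projection of $e_j$ onto the orthogonal complement of the gradients $(D_i\phi)_i$. Put $b^j_i(x)=(\omega_i\Phi^j_i)(T_x\omega)$. These variables are integrable, and orthogonality gives
$$\sum_i\big(b^j_i(x)-b^j_i(x-e_i)\big)=0,\qquad\mathbb E\,b^j_k(0)=\sum_i\mathbb E[\omega_i\Phi^j_i\Phi^k_i]=\vartheta A_{jk}.\tag{7.2}$$

**(G2).** For smooth $u$ and bounded $\phi_j$, take
$$u_n(x)=u(x/n)+n^{-1}\sum_j\partial_ju(x/n)\,\phi_j(T_x\omega).$$
The ergodic theorem gives
$$\mathcal E_n(u_n)\to\vartheta^{-1}\int\sum_i\mathbb E\Big[\omega_i\Big(\sum_j\partial_ju\,(\delta_{ij}+D_i\phi_j)\Big)^2\Big].$$
Let $e_j+D\phi_j\to\Phi^j$ and take a diagonal sequence.

The matrix $A$ is positive definite. Otherwise choose $\xi\ne0$ with $A\xi=0$. By the construction above and truncation, each function $\sin(k\,\xi\cdot x)$ has approximations bounded by $1$ whose energies tend to $0$. A diagonal sequence, with $k\to\infty$, tends weakly to $0$ while its squared norms tend to $1/2$. This contradicts (H2).

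**(G1).** Let $\zeta$ be a smooth vector field compactly supported in $(0,1)^d$. Extend $u_n$ by zero off $\mathcal C$. Completing the square gives, for large $n$,
$$\begin{aligned}\mathcal E_n(u_n)\ge{}&\frac2N\sum_{x,i,j}n\big(u_n(x+e_i)-u_n(x)\big)\zeta_j(x/n)\,b^j_i(x)\\&-\frac1N\sum_{x,i}\omega_i(T_x\omega)\Big(\sum_j\zeta_j(x/n)\Phi^j_i(T_x\omega)\Big)^2 .\end{aligned}$$
The second term converges to $-\int\zeta\cdot A\zeta$. By summation by parts and (7.2), the first equals
$$-\frac2N\sum_{x,i,j}u_n(x)\,\partial_i\zeta_j(x/n)\,b^j_i(x-e_i)+o(1).$$
Only sites of $\mathcal C$ contribute. Replace $u_n$ by a continuous $f$ with the same uniform bound. For any integer $M$, the upper limit of the error is at most
$$CM\|u-f\|+C\sum_{i,j}\mathbb E\big[|b^j_i(0)|;\,|b^j_i(0)|>M\big].$$
This can be made arbitrarily small. The ergodic theorem therefore gives
$$\liminf_n\mathcal E_n(u_n)\ge-2\int u\operatorname{div}(A\zeta)-\int\zeta\cdot A\zeta .$$
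Since $A$ is positive definite, the supremum over $\zeta$ is $\mathcal E(u)$.

Lemma 7.1 gives (H1). Hypothesis (H3) holds because $J=0$.

### (b) Long jumps

For smooth $u$, Riemann sums give $u|_{V_n}\Rightarrow u$, since pairs at distance at most $\delta$ contribute $O(\delta^{2-\alpha})$. This proves (G2). It also proves (H3), because $J_n\to J$ vaguely off the diagonal.

For (G1), replace the kernel by the continuous kernel $M\wedge|x-y|^{-d-\alpha}$, pass to the limit in $n$, and let $M\to\infty$. Finally,
$$\delta^{-d}N^{-2}\sum_{|x-y|\le\delta}(\nabla u)^2\le2\delta^\alpha\mathcal E_n(u).$$
Averaging over cubes, as above, proves (H2).

### (c) Resistance limits

We use the following facts from [Ki, Chapters 4, 6 and 9]; see also [Cr, §§2–3]. A resistance form on a compact resistance space is a regular Dirichlet form for every finite measure of full support. Its elements satisfy $|u(x)-u(y)|^2\le R(x,y)\mathcal E(u)$. If $\alpha$ is a finitely supported signed measure of total mass zero, then
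$$u_\alpha=-\tfrac12\sum_y\alpha(y)R(\cdot,y)\in\mathcal F,\qquad\mathcal E(u_\alpha,v)=\alpha(v)\quad(v\in\mathcal F).$$
It follows that the functions $u_\alpha$, plus constants, are dense in $\mathcal F$. The same facts hold for $\mathcal E_n$ and $R_n$.

**(H2).** We have $|\nabla u_n|^2\le C(R(x,y)+o(1))$. So $u_n$ is uniformly within $o(1)$ of the restriction of a uniformly bounded, uniformly $\frac12$-Hölder function on $Z$. Apply Arzelà–Ascoli. Since $m$ has full support in $X$ and $V_n\to X$, this also shows that such a sequence, if it converges in the sense $\to$, converges uniformly on $V_n$ to any continuous extension of its limit.

**(G1) and (G2).** Move the atoms of $\alpha$ to nearest points of $V_n$, obtaining $\alpha_n$. The formulas above give $u_{\alpha_n}\Rightarrow u_\alpha$, which proves (G2). If $u_n\to u$ with bounded supremum norm and bounded energy, then
$$\mathcal E_n(u_n)\ge2\alpha_n(u_n)-\mathcal E_n(u_{\alpha_n})\to2\alpha(u)-\mathcal E(u_\alpha).$$
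By the Riesz representation theorem, the supremum over $\alpha$ is $\mathcal E(u)$. This proves (G1), and hence (H1).

**(H3).** Take nonnegative $u,v\in\mathcal F$ with disjoint supports, and extend them continuously to $Z$ with disjoint supports. Choose bounded $u_n\Rightarrow u$ and $v_n\Rightarrow v$. Let $\epsilon_n\to0$ bound their uniform errors. Replace them by $(u_n-\epsilon_n)_+$ and $(v_n-\epsilon_n)_+$.

This operation lowers the energy, so by Lemma 3.1(a) it preserves $\Rightarrow$. The new functions are supported in the supports of the extensions. Therefore
$$\int u_n(x)v_n(y)\,dJ_n=-\mathcal E_n(u_n,v_n)\to-\mathcal E(u,v)=\int u(x)v(y)\,dJ .$$
By regularity of $\mathcal E$, these identities bound $J_n$ locally off the diagonal and identify every vague limit there as $J$.

Now take any $u\in\mathcal F$ and a bounded sequence $u_n\Rightarrow u$. For $g$ as in (H3), the functions $g(\nabla u_n)$ converge uniformly and vanish on a fixed neighbourhood of the diagonal for large $n$. Hence $\int g(\nabla u_n)\,dJ_n\to\int g(\nabla u)\,dJ$. This completes the proof of Theorem 2. ∎
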